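\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\E{\mathbf{E}}
\renewcommand\P{\mathbf{P}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\tr{\operatorname{tr}}
\newcommand\diag{\operatorname{diag}}
\newcommand\eps{\varepsilon}
\newcommand\ii{\mathrm{i}}
\newcommand\jb[1]{\langle #1\rangle}
\newcommand\CS{\mathcal{S}}
\newcommand\CA{\mathcal{A}}
\newcommand\CH{\mathcal{H}}
\newcommand\CN{\mathcal{N}}
\newcommand\CX{\mathcal{X}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

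\title[Universality of the orthogonality catastrophe]{Universality of the orthogonality catastrophe for Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the overlap between the ground states of two free Fermi gases, whose one-particle Hamiltonians are an $n\times n$ Wigner matrix and a finite rank deformation of it. We show that the overlap is $n^{-\gamma}$ times a factor which converges in distribution, where $\pi^2\gamma$ is the sum of the squared phase shifts at the Fermi energy. After an explicit normalization, the limit law depends only on the symmetry class and on the phase shifts, and it has no atoms. The signs, strengths and directions of the deformation are arbitrary.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Wigner matrices and Fermi seas}

This paper determines how the ground state of a gas of free fermions responds to an impurity when the one-particle Hamiltonian is a large random matrix. This is the standard model for an impurity in a chaotic quantum dot. We work with the following ensembles.

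\begin{definition}[Wigner matrices]\label{def:wigner}
Let $\beta=1$ and $\F=\R$, or $\beta=2$ and $\F=\C$. A \emph{Wigner matrix} is a random self-adjoint $n\times n$ matrix $W=(w_{ij})$ over $\F$ with the following properties.
\begin{itemize}
\item The variables $w_{ii}$, $\Re w_{ij}$, $\Im w_{ij}$ ($i<j$) are independent and centered.
\item For $i<j$, each of the $\beta$ real components of $w_{ij}$ has variance $1/(\beta n)$. The diagonal entries have variance $\sigma^2/n$, with $\sigma>0$ fixed.
\item For every $k$, $\E|\sqrt n\,w_{ij}|^k$ is bounded uniformly in $i,j,n$.
\end{itemize}
\end{definition}

Examples are the GOE, the GUE, and symmetric matrices of random signs.

Throughout, we fix a \emph{Fermi energy} $E\in(-2,2)$, an integer $r\ge1$, and a matrix $\Theta=\diag(\theta_1,\dots,\theta_r)$ with real nonzero $\theta_a$. A \emph{frame} is a matrix $X\in\F^{n\times r}$ with $X^*X=I$. The impurity is $V=X\Theta X^*$, where $X$ is any deterministic frame.

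\begin{definition}[Ground state overlap]\label{def:overlap}
Let $M$ be the number of eigenvalues of $W$ in $(-\infty,E]$. Let $v_1,\dots,v_M$ and $v'_1,\dots,v'_M$ be orthonormal eigenvectors for the $M$ lowest eigenvalues of $W$ and of $W+V$. The \emph{overlap} is
$$S_n:=\big|\det(v_i^*v'_j)_{1\le i,j\le M}\big|^2 .$$
\end{definition}

This is the squared inner product of the $M$-particle ground states $v_1\wedge\dots\wedge v_M$ and $v'_1\wedge\dots\wedge v'_M$. If the $M$th and $(M+1)$st eigenvalues of $W+V$ coincide, any measurable choice of the $v_j'$ is allowed.

\subsection{Anderson's exponent}

Let $\rho_{sc}(\lambda)=\frac1{2\pi}\sqrt{(4-\lambda^2)_+}$ and $m(\zeta)=\int\rho_{sc}(\lambda)(\lambda-\zeta)^{-1}d\lambda$, and put $\rho:=\rho_{sc}(E)$. The \emph{spectral shift function} of a coupling $\theta$ is
$$\xi_\theta(\lambda):=\frac1\pi\arg\big(1+\theta\, m(\lambda+\ii0)\big).$$
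The argument is taken in $[0,\pi]$ if $\theta>0$, and in $[-\pi,0]$ if $\theta<0$. The \emph{phase shifts} and the \emph{Anderson exponent} are
$$\delta_a:=\pi\,\xi_{\theta_a}(E),\qquad \gamma:=\frac1{\pi^2}\sum_{a=1}^r\delta_a^2 .$$
We write $\delta=\diag(\delta_1,\dots,\delta_r)$. Note that $0<|\delta_a|<\pi$.

\begin{example}
At $E=0$ one has $\delta_a=\arctan\theta_a$. In general, $|\delta_a|>\pi/2$ exactly when $\theta_aE>2$.
\end{example}

Anderson \cite{A1,A2} predicted in 1967 that in a clean metal the overlap decays as a power of the size of the system, with an exponent given by the squared phase shifts. This is the \emph{orthogonality catastrophe}. Rigorous results came much later. For Schr\"odinger operators, power law upper bounds with $\sin^2\delta_a$ in place of $\delta_a^2$ were proved by K\"uttler, Otte and Spitzer \cite{KOS} and by Gebert, K\"uttler and M\"uller \cite{GKM}. Gebert, K\"uttler, M\"uller and Otte \cite{GKMO} improved $\sin^2\delta_a$ to $\arcsin^2|\sin\delta_a|$, and conjectured that this is sharp when no phase shift exceeds $\pi/2$ in modulus. Gebert \cite{G} obtained the exact exponent for a point interaction, using a product formula which is special to rank one. Dietlein, Gebert and M\"uller \cite{DGM} treated random Schr\"odinger operators in the localized regime.

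\subsection{The universality prediction and earlier work}

For disordered or chaotic systems with extended states, the overlap is expected to remain random in the limit. Broad distributions were found by Gefen, Berkovits, Lerner and Altshuler \cite{GBLA} for diffusive conductors, and by Vallejos, Lewenkopf and Gefen \cite{VLG} for weak perturbations of random matrices; see also \cite{AB}.

The work closest to ours is that of Hentschel, Ullmo and Baranger \cite{HUB}. They considered a rank one impurity of arbitrary strength in the circular ensembles, and sampled the overlap from the joint eigenvalue density of Aleiner and Matveev \cite{AM}. They observed numerically that, after division by the overlap of a model without fluctuations, the distribution depends only on $\beta$ and on the phase shift at the Fermi energy. They also computed an approximation to it in which only the two levels nearest to the Fermi energy are treated exactly.

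As far as we know, this universality has not been proved for any ensemble. In rank $r\ge2$, where the overlap is no longer a function of the two spectra, we know of no rigorous determination even of the exponent for the GUE.

\subsection{The universality theorem}

The function $\xi_\theta$ is bounded, compactly supported, and Lipschitz near $E$. Hence the limit
\begin{equation}\label{eq:const}
C(E,\theta):=\lim_{\eps\to0}\eps^{-\xi_\theta(E)^2}\exp\Big(-\int_{-\infty}^{E-\eps}\!\int_{E+\eps}^\infty\frac{\xi_\theta(\lambda)\xi_\theta(\mu)}{(\mu-\lambda)^2}\,d\mu\,d\lambda\Big)
\end{equation}
exists in $(0,\infty)$. Our deterministic normalization is
$$\bar S(N):=N^{-\gamma}\prod_{a=1}^rC(E,\theta_a).$$

\begin{theorem}[Universality of the overlap]\label{thm:main}
There is a random variable $\CS_{\beta,\delta}$ with values in $[0,\infty)$, whose law depends only on $\beta$ and $\delta$, such that the following hold.
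\begin{itemize}
\item[(i)] For every Wigner ensemble and every sequence of deterministic frames,
$$\frac{S_n}{\bar S(n\rho)}\longrightarrow\CS_{\beta,\delta}\qquad\text{in distribution as }n\to\infty.$$
\item[(ii)] The law of $\CS_{\beta,\delta}$ has no atoms. In particular $\CS_{\beta,\delta}>0$ almost surely. For each $\eps>0$, both $\P(\CS_{\beta,\delta}<\eps)$ and $\P(\CS_{\beta,\delta}>1/\eps)$ are positive.
\end{itemize}
\end{theorem}

The limit is expressed in \eqref{eq:limit} below through a Fredholm determinant, built from the sine process and independent Gaussian vectors. Parts (i) and (ii) together give the exact exponent, with a bounded error.

\begin{corollary}[Exact exponent]
The sequence $\log S_n+\gamma\log n$ converges in distribution to a finite, non-constant random variable. In particular $\log S_n/\log n\to-\gamma$ in probability.
\end{corollary}

\begin{remark}
Phase shifts larger than $\pi/2$ are allowed. In that case $\gamma$ is strictly larger than the exponent $\pi^{-2}\sum_a\arcsin^2|\sin\delta_a|$ of \cite{GKMO}.
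\end{remark}

\begin{remark}
As in \cite{GKM,GKMO}, we fix the Fermi energy and let it determine the number of particles. The simulations in \cite{HUB} fix the number of particles instead. We do not treat that variant, in which the spacing at the Fermi level is sampled differently.
\end{remark}

\subsection{Notation}

We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$ for large $n$, with $C$ independent of $n$. We write $A\asymp B$ if $A\lesssim B\lesssim A$. An event has \emph{overwhelming probability} if it fails with probability $O(n^{-D})$ for every $D$. We write $A\prec B$ if, for each $\eps>0$, $|A|\le n^\eps B$ with overwhelming probability. We put $\jb z=1+|z|$, and $n_+(A)$ is the number of positive eigenvalues of $A$. Finally, $r_+:=n_+(\Theta)=n_+(\delta)$ and $\Lambda:=\rho\Theta$.

\section{Preliminaries}

\subsection{Tools from linear algebra}

A \emph{system} consists of a finite self-adjoint matrix $H$ and a matrix $Y$ with $r$ columns. Its perturbed Hamiltonian is $H':=H+Y\Lambda Y^*$.

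We label the eigenvalues $x_i$ of $H$ increasingly so that $x_0\le0<x_1$. We label the eigenvalues $y_i$ of $H'$ increasingly by the same set of integers. Let $u_i,u_i'$ be the corresponding orthonormal eigenvectors, and let $P,P'$ be the projections onto the spans of those with $i\le0$. The overlap of the system is
$$S=|\det O|^2,\qquad O:=(u_i^*u'_j)_{i,j\le0}.$$
We call the $x_i$ the \emph{levels}, and the vectors $g_i:=Y^*u_i$ the \emph{marks}. Set
$$Z(z):=\Lambda^{-1}+\sum_i\frac{g_ig_i^*}{x_i-z},\qquad T(z):=Z(z)^{-1}.$$
We use the standard identities
\begin{align}
(H'-z)^{-1}&=(H-z)^{-1}-(H-z)^{-1}YT(z)Y^*(H-z)^{-1},\label{eq:krein}\\
\det\big(\Lambda Z(z)\big)&=\prod_i\frac{y_i-z}{x_i-z}.\label{eq:pertdet}
\end{align}

Suppose that $t\in\R$ is not a level and that $Z(t)$ is invertible. Let $k(t)$ be the index with $x_{k(t)}<t<x_{k(t)+1}$, and put
\begin{equation}\label{eq:count}
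\CN(t):=k(t)+n_+(Z(t))-r_+ .
\end{equation}
We call such a $t$ a \emph{Fermi point} if $\CN(t)=0$.

\begin{lemma}[Counting]\label{lem:count}
One has $y_j<t$ if and only if $j\le\CN(t)$. In particular, $y_0<t<y_1$ at a Fermi point.
\end{lemma}

\begin{proof}
By \eqref{eq:pertdet}, $t$ is not an eigenvalue of $H'$. The two Schur complements of
$\left(\begin{smallmatrix}H-t&Y\\Y^*&-\Lambda^{-1}\end{smallmatrix}\right)$
are $H'-t$ and $-Z(t)$. Counting negative eigenvalues in both ways gives
$\#\{j:y_j<t\}+r_+=\#\{i:x_i<t\}+n_+(Z(t))$.
\end{proof}

Let $t$ be a Fermi point, and let $\Gamma=t+\ii\R$, oriented upwards. A \emph{weight} is a function $f$ with the following properties: it is holomorphic and zero-free on a half-plane $\Re z<t'$ with $t'>\max(t,0)$; it is positive on the real axis; and $|f(z)|^{\pm1}=O(\jb z^{p})$ on $\Re z\le t$ for some $p<1$. Given a weight, put
$$\psi_x(z):=\frac{f(z)^{1/2}f(x)^{-1/2}}{x-z},\qquad
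\ell(Z):=\frac1{2\pi\ii}\int_\Gamma\log f(z)\,\tr\big(Z(z)^{-1}Z'(z)\big)\,dz .$$
Let $\CH=L^2(\Gamma,|dz|/2\pi;\C^r)$, on which $T$ acts by multiplication. Define maps $B$ and $\tilde B$ between $\ell^2(\{i\le0\})$ and $\CH$ by
$$Be_k=\psi_{x_k}g_k,\qquad(\tilde B\phi)_i=\int_\Gamma\psi_{x_i}(z)\,g_i^*\phi(z)\,\frac{|dz|}{2\pi}.$$
We write $\Psi_x$ for the finite rank operator $\phi\mapsto\psi_x\int_\Gamma\psi_x\phi\,|dz|/2\pi$ on $\CH$. Thus
$$J:=B\tilde B=\sum_{i\le0}\Psi_{x_i}\,g_ig_i^* .$$

\begin{lemma}[Weighted overlap]\label{lem:weighted}
Let $\mathbf x=\diag(x_i)_{i\le0}$ and $\mathbf y=\diag(y_i)_{i\le0}$, and set
$$A_f:=f(\mathbf x)^{-1/2}\,O\,f(\mathbf y)\,O^*f(\mathbf x)^{-1/2}.$$
Then
\begin{equation}\label{eq:weighted}
A_f=\diag(1_{x_i<t})_{i\le0}+\tilde BTB,\qquad S=\Pi\,e^{-\ell(Z)}\det A_f,
\end{equation}
where $\Pi:=\prod_{t<x_i\le0}f(x_i)\big/\prod_{0<x_i<t}f(x_i)$.
\end{lemma}

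\begin{proof}
The difference of the resolvents in \eqref{eq:krein} is $O(|z|^{-2})$. We may therefore close $\Gamma$ to the left, which gives
$$f(H')P'-f(H)1_{H<t}=\frac1{2\pi\ii}\int_\Gamma f(z)(H-z)^{-1}YT(z)Y^*(H-z)^{-1}\,dz.$$
Taking matrix elements between $u_i$ and $u_k$ gives the first identity. In the same way, \eqref{eq:pertdet} gives $\ell(Z)=\sum_{y_j<t}\log f(y_j)-\sum_{x_i<t}\log f(x_i)$. The second identity now follows from $\det A_f=S\prod_{i\le0}f(y_i)/f(x_i)$.
\end{proof}

\subsection{Tools from random matrix theory}

For a Wigner matrix $W$, write $G(\zeta)=(W-\zeta)^{-1}$ and $s(\zeta)=\frac1n\tr G(\zeta)$. We quote two results.

\begin{theorem}[Isotropic local law {\cite[Theorem 2.12]{BEKYY}}, norm bound \cite{EYY}]\label{thm:local}
Fix $\omega>0$. Uniformly in deterministic unit vectors $v,v'$, and in $\zeta$ with $|\zeta|\le1/\omega$ and $\Im\zeta\ge n^{-1+\omega}$,
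$$v^*G(\zeta)v'-m(\zeta)v^*v'\prec(n\Im\zeta)^{-1/2}.$$
Moreover, $\|W\|\le3$ with overwhelming probability.
\end{theorem}

\begin{theorem}[Fixed energy universality \cite{BEYY}]\label{thm:sine}
The eigenvalue point process of $n\rho(W-E)$ converges in distribution to $\mathrm{Sine}_\beta$, the bulk limit of the GOE or GUE. This is a simple stationary point process of intensity one, unbounded in both directions.
\end{theorem}

The references assume that the variances in each row sum to one. This is arranged by multiplying $W$ by $1+O(1/n)$, which is harmless because both results are uniform in the energy. Theorem \ref{thm:sine} is stated in \cite{BEYY} for correlation functions, and these determine $\mathrm{Sine}_\beta$.

We next record two Taylor expansions. Write $W=\sum_pw_pQ_p$. Here $(Q_p)$ is the orthonormal basis of the self-adjoint matrices formed by the $e_ie_i^*$ and the $\varpi e_ie_j^*+\bar\varpi e_je_i^*$ for $i<j$, with $\varpi=1/\sqrt2$ and, if $\beta=2$, also $\varpi=\ii/\sqrt2$. The $w_p$ are independent, and the off-diagonal ones have variance $2/(\beta n)$. Let $\partial_p=\partial/\partial w_p$.

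For $|\zeta|\le3$ and $\eta=\Im\zeta\gtrsim1/n$, we have $v^*G(\zeta)v'\prec1$. Indeed,
$$|\partial_\eta\, v^*Gv'|\le\eta^{-1}(\Im v^*Gv)^{1/2}(\Im v'^*Gv')^{1/2},$$
and $\eta\Im v^*Gv$ increases with $\eta$, so we can integrate down from $\eta=n^{-1+\omega}$. Since $w_p\prec n^{-1/2}$, the resolvent identity shows that the bound persists, uniformly, when a single $w_p$ is multiplied by a factor in $[-1,1]$.

Call $F(W)$ \emph{tame} if it is a fixed smooth function, with derivatives of polynomial growth, of boundedly many such quantities $v^*G(\zeta)v'$ and $s(\zeta)$. We also call tame any derivative of such a function in deterministic directions of bounded rank and norm. Tame functions are $\prec1$ in the uniform sense just described, and are always $O(n^{O(1)})$. Taylor's formula therefore gives the cumulant expansion (cf.\ \cite{KKP})
\begin{equation}\label{eq:cumulant}
\E w_pF-\E w_p^2\,\E\partial_pF-\tfrac12\E w_p^3\,\E\partial_p^2F\prec n^{-2}.
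\end{equation}
It also gives the following form of the Lindeberg swapping argument, which was brought to local spectral statistics by Tao and Vu \cite{TV}.

\begin{lemma}[Swapping]\label{lem:swap}
Let $W,\tilde W$ be Wigner matrices with the same variances, whose coordinates have the same laws with at most $k$ exceptions. Then $\E F(W)-\E F(\tilde W)\prec kn^{-3/2}$ for tame $F$.
\end{lemma}

\begin{proof}
Replace the exceptional coordinates one at a time. Each intermediate matrix is a Wigner matrix. At each step, expand $F$ to second order about $w_p=0$. The polynomial terms have equal expectations, and the remainder is $\prec n^{-3/2}$.
\end{proof}

\section{Overview of the proof}

\subsection{Strategy}

This subsection is informal. Put $N=n\rho$, and measure energy from $E$ in units of the mean spacing $1/N$. Each of the $\log N$ scales between $1$ and $N$ contributes equally to $\log S_n$. On large scales $Z$ is close to a deterministic diagonal matrix, so the randomness should come from the first few scales. We would like to compare $PP'P$ with the same operator in a deterministic diagonal model, and to show that the difference converges in trace norm.

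There are three obstacles. First, such a comparison requires a uniformly bounded inverse, which cannot be expected when some $|\delta_a|\ge\pi/2$. We restore it by inserting a power weight $f$ as in Lemma \ref{lem:weighted}. Power weights are the classical remedy for singular integral operators with discontinuous symbols; see \cite{BS}. The point here is that one weight serves all $r$ channels, because $0,\delta_1,\dots,\delta_r$ lie in an interval of length less than $\pi$.

Second, the limiting determinant might vanish, and then the exponent would be wrong. We show that it is analytic in the marks, and that it is nonzero when all marks in a large and suitably asymmetric window are set to zero.

Third, Theorem \ref{thm:local} says nothing about the scales between $1$ and $n^\omega$, and these cannot be neglected. We cover them by showing that the law of $X^*GX$ hardly depends on the frame $X$. This only requires swapping one row of $W$ at a time, so no condition on the third or fourth moments appears.

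\subsection{High-level proof of Theorem \ref{thm:main}}

We attach to a Wigner matrix the system
\begin{equation}\label{eq:wsystem}
N=n\rho,\qquad H=N(W-E),\qquad Y=\sqrt n\,X .
\end{equation}
Then $H'=N(W+V-E)$, the overlap is $S_n$, and $Z(z)=\Lambda^{-1}+\rho^{-1}X^*G(E+z/N)X$. The deterministic approximation to $Z$ is
$$Z_N^{sc}(z):=\Lambda^{-1}+\rho^{-1}m(E+z/N).$$
Since $\Im m(E+\ii0)=\pi\rho$, we have
\begin{equation}\label{eq:cot}
\lim_{N\to\infty}Z^{sc}_N(z)=\Lambda^{-1}+\rho^{-1}m(E+\ii0)=\pi(\cot\delta+\ii)\qquad(\Im z>0).
\end{equation}
Let $\Omega:=\{z:|z|\ge1,\ |\Im z|\ge|z|/4\}$.

\begin{definition}[Good sequences]\label{def:good}
A deterministic sequence of systems, together with numbers $N=N_n\to\infty$, is \emph{good} if the following hold.
\begin{itemize}
\item[(G1)] For each $i\in\mathbb Z$, the $i$th level and the $i$th mark converge to limits $x_i\in\R$ and $g_i\in\F^r$. The $x_i$ are strictly increasing, unbounded in both directions, and $x_0<0<x_1$.
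\item[(G2)] $\|Z_n(z)-Z_N^{sc}(z)\|\lesssim|z|^{-1/5}$ uniformly in $z\in\Omega$.
\end{itemize}
A \emph{configuration} is a family $\CX=(x_i,g_i)_{i\in\mathbb Z}$ which is the limit of a good sequence.
\end{definition}

We collect some immediate consequences. Taking imaginary parts in (G2) at $z=\ii R$ gives
\begin{equation}\label{eq:carleson}
\sum_{|x_i|\le R}|g_i|^2\lesssim R\qquad(R\ge1),
\end{equation}
uniformly in $n$ and also in the limit. Hence $Z_n(z)-Z_n(\ii R)$ converges for each $R$. Letting $R\to\infty$ and using (G2), we see that $Z_n$ converges locally uniformly off the levels. Its limit $Z$ satisfies
\begin{equation}\label{eq:Zlimit}
\begin{gathered}
Z(z)-Z(z')=\sum_ig_ig_i^*\Big(\frac1{x_i-z}-\frac1{x_i-z'}\Big),\\
Z(z)=\pi(\cot\delta\pm\ii)+O(|z|^{-1/5})\qquad(z\in\Omega,\ \pm\Im z>0).
\end{gathered}
\end{equation}
So $Z$ depends only on $\CX$ and $\delta$. (Scalar limits of this type were studied in \cite{AW}.) By \eqref{eq:Zlimit} the marks span $\F^r$. Hence $\Im Z(z)$ is definite, and $Z(z)$ is invertible, for every non-real $z$.

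We define Fermi points of $\CX$ by \eqref{eq:count}, and call $\CX$ \emph{regular} if it has one. A Fermi point of $\CX$ is a Fermi point of the $n$th system for large $n$.

Two operations preserve goodness. The first is to change finitely many marks, which changes $Z_n$ by $O(1/|z|)$ on $\Omega$. The second is the \emph{dilation}
$$(H,Y,N)\mapsto(H/K,\,Y/\sqrt K,\,N/K),\qquad K\ge1 .$$
It replaces $Z(z)$ by $Z(Kz)$ and does not change the overlap.

Theorem \ref{thm:main} follows from three propositions. The first is deterministic, and is proved in Sections \ref{sec:model} and \ref{sec:converge}.

\begin{proposition}[Good sequences have convergent overlaps]\label{prop:converge}
If a good sequence has a regular limit $\CX$, then $S_n/\bar S(N)$ converges to a finite number $\CS_\delta(\CX)$ which depends only on $\CX$ and $\delta$. If finitely many marks are allowed to vary, regularity is an open condition, and $\CS_\delta$ is real analytic where it holds.
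\end{proposition}

Let $\CX_\beta$ consist of the points of $\mathrm{Sine}_\beta$, together with independent standard Gaussian marks in $\F^r$, normalized by $\E g_ig_i^*=I$. The next proposition is proved in Section \ref{sec:wigner}. It shows in particular that $\CX_\beta$ is almost surely a configuration.

\begin{proposition}[Wigner matrices give good sequences]\label{prop:wigner}
Every sequence of values of $n$ tending to infinity has a subsequence along which the matrices can be coupled, and the phases of their eigenvectors chosen, so that the systems \eqref{eq:wsystem} almost surely form a good sequence. The limit has the law of $\CX_\beta$.
\end{proposition}

The last proposition is proved in Section \ref{sec:atoms}.

\begin{proposition}[The limit has no atoms]\label{prop:atoms}
Almost surely $\CX_\beta$ is regular. The random variable $\CS_\delta(\CX_\beta)$ has the properties in Theorem \ref{thm:main}(ii).
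\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set $\CS_{\beta,\delta}:=\CS_\delta(\CX_\beta)$. By the three propositions, every subsequence has a further subsequence along which $S_n/\bar S(n\rho)$ converges in distribution to $\CS_{\beta,\delta}$. This proves (i). Part (ii) is contained in Proposition \ref{prop:atoms}.
\end{proof}

\section{The comparison model is uniformly invertible}\label{sec:model}

\subsection{Choice of parameters}

Put $q_a=\delta_a/\pi$. The points $1+\theta m(E+\ii0)$, $\theta\in\R$, form a line which misses the origin. Hence the smallest interval $[c-b,c+b]$ containing $0,q_1,\dots,q_r$ has $b<1/2$. Fix $0<\alpha\le1/5$ with $\alpha+b<1/2$. Unless another weight is indicated, from now on
$$f(z):=(1-z)^{-2c}.$$

Choose $\kappa>0$ so that $\pi\cot\delta_a-\log\kappa$ is nonzero and has the sign of $\delta_a$, for every $a$. This is possible: by \eqref{eq:cot}, $\log\kappa=\Re m(E+\ii0)/\rho$ is one solution. Define
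$$Z^0(z):=\pi\cot\delta+\log\frac{1+z}{\kappa-z},\qquad z\in D:=\C\setminus\big((-\infty,-1]\cup[\kappa,\infty)\big).$$
Choose $0<\eps_0<\min(1,\kappa)/10$ so that the diagonal entries of $Z^0$ do not vanish on $[-2\eps_0,2\eps_0]$. All these conditions involve only $\delta$, and we make the choices as functions of $\delta$. Fix $t$ with $|t|\le\eps_0$, and let $\Gamma=t+\ii\R$.

Call a weight $\tilde f$, possibly depending on $n$, \emph{moderate} if
$$\Big|\frac{\tilde f(z)}{\tilde f(z')}\Big|\lesssim\max\Big(\frac{\jb z}{\jb{z'}},\frac{\jb{z'}}{\jb z}\Big)^{2b}\qquad(\Re z,\Re z'\le\eps_0).$$
The weight $f$ is moderate because $|c|\le b$.

\begin{lemma}[Moderate weights]\label{lem:moderate}
Let $\psi$ be formed with a moderate weight. For $\Re\zeta\le-\frac14-|\Im\zeta|$,
$$\|\psi_\zeta\|_{L^2(\Gamma)}\lesssim\jb\zeta^{-1/2},\qquad\|\jb z^{-\alpha}\psi_\zeta\|_{L^2(\Gamma)}\lesssim\jb\zeta^{-1/2-\alpha}.$$
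The kernel $\psi_x(z)$ defines an operator of norm $O(1)$ from $L^2(-\infty,-1)$ to $L^2(\Gamma)$.
\end{lemma}

\begin{proof}
For such $\zeta$ and for $z\in\Gamma$ we have $|\zeta-z|\gtrsim\jb\zeta+\jb z$. Hence
$$|\psi_\zeta(z)|\lesssim\frac{\max(\jb z/\jb\zeta,\jb\zeta/\jb z)^b}{\jb\zeta+\jb z}.$$
The first two bounds follow by integration, since $\alpha+b<1/2$. The last follows from Schur's test with the test functions $\jb x^{-1/2}$ and $\jb z^{-1/2}$.
\end{proof}

\subsection{The model}

We compare with the rescaled semicircle law from which the interval $[-1,\kappa]$ has been removed. Put
$$\nu_n(dx):=\rho^{-1}\rho_{sc}(E+x/N)\,1_{x\notin[-1,\kappa]}\,dx,\qquad Z^0_n(z):=\Lambda^{-1}+\int\frac{\nu_n(dx)}{x-z},$$
$$T_n^0:=(Z^0_n)^{-1},\qquad J_n^0:=\int_{x<0}\Psi_x\,\nu_n(dx).$$
Off the real axis,
\begin{equation}\label{eq:gap}
Z_n^0(z)=Z_N^{sc}(z)-\frac1\rho\int_{-1}^\kappa\frac{\rho_{sc}(E+x/N)}{x-z}\,dx .
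\end{equation}
The densities of the $\nu_n$ are uniformly bounded and tend to $1$ outside the gap. By \eqref{eq:cot} and Vitali's theorem, $Z_n^0\to Z^0$ locally uniformly on $D$.

We also have
\begin{equation}\label{eq:T0}
\sup_\Gamma\|T_n^0\|\lesssim1 .
\end{equation}
On compact parts of $\Gamma$ this follows from the convergence to $Z^0$. For large $|z|$ it follows from \eqref{eq:gap}, because $|1+\theta_am|$ is bounded below on a narrow vertical strip around $E$.

\begin{proposition}[The comparison model]\label{prop:model}
For large $n$, the operator $1+T_n^0J_n^0$ is invertible on $\CH$. The inverses converge strongly to an operator which depends only on $\delta$ and $t$. Moreover,
$$\det(1+T_n^0J_n^0)=S_n^0\,e^{\ell(Z_n^0)},\qquad S_n^0=(c_\delta+o(1))\,\bar S(N),$$
where $c_\delta>0$ depends only on $\delta$.
\end{proposition}

\begin{proof}
All these operators are direct sums over the $r$ channels. We treat one channel and omit its index.

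\emph{Step 1: the phase.} Let $h=\rho\theta Z_n^0$. Then $\pm h$ is a Herglotz function and $h(\infty)=1$. Hence
$$h(z)=\exp\int\frac{\xi_n(x)}{x-z}\,dx,\qquad\xi_n(x):=\frac1\pi\arg h(x+\ii0),\qquad|\xi_n|\le1 .$$
For large $n$, $h$ is positive on $[-2\eps_0,2\eps_0]$, so $\xi_n$ vanishes there. By \eqref{eq:gap},
\begin{equation}\label{eq:hboundary}
h(x+\ii0)=1+\theta m(E+x/N+\ii0)+O(1/|x|)\qquad(|x|\ge2+2\kappa).
\end{equation}
Near $E$, the function $\Im m(\lambda+\ii0)$ is bounded below and $\xi_\theta$ is Lipschitz. So there is $c_0>0$ such that $\xi_n$ is supported in $|x|\le N/c_0$ and
\begin{equation}\label{eq:xi}
\xi_n(x)=\xi_\theta(E+x/N)+O(\jb x^{-1})=q+O\big(\jb x^{-1}+|x|/N\big)\qquad(|x|\le c_0N).
\end{equation}

Factor $h=h_+h_-$, where $h_\pm(z)=\exp\int_{\pm x>0}\xi_n(x)(x-z)^{-1}dx$. For $\Re z\le\eps_0$ and $x\ge2\eps_0$ we have $|x-z|\gtrsim\jb x$. By \eqref{eq:xi}, replacing $\xi_n$ with $q1_{[1,N]}$ therefore changes $\log h_+(z)$ by $O(1)$. This gives
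$$|h_+(z)|\asymp\max(1,N/\jb z)^{q}\qquad(\Re z\le\eps_0).$$
Consider the \emph{dual weight} $f^\sharp:=h_+^2/f$. Its modulus is comparable to $N^{2q}\jb z^{2(c-q)}$ for $\jb z\le N$, and to $\jb z^{2c}$ for $\jb z\ge N$. Since $|c-q|\le b$ and $|c|\le b$, the dual weight is moderate.

\emph{Step 2: two exact identities.} Let $\nu^-$ be the restriction of $\nu_n$ to the negative axis. For a weight $\tilde f$, let $B:L^2(\nu^-)\to L^2(\Gamma)$ and $\tilde B:L^2(\Gamma)\to L^2(\nu^-)$ have kernel $\psi_x(z)$, and set $A_{\tilde f}:=1+\tilde BT_n^0B$. We claim that
\begin{equation}\label{eq:dual}
A_fA_{f^\sharp}=A_{f^\sharp}A_f=1,\qquad\det A_f=S_n^0\,e^{\ell(Z_n^0)},
\end{equation}
where
\begin{equation}\label{eq:S0}
S_n^0:=\exp\Big(-\int_{-\infty}^0\int_0^\infty\frac{\xi_n(x)\xi_n(y)}{(y-x)^2}\,dy\,dx\Big).
\end{equation}

Fix $n$. First replace $\nu_n$ by a finitely supported measure on its support, close enough that $h$ remains positive on $[-2\eps_0,2\eps_0]$. This measure defines a system of rank one in which $t$ is a Fermi point, and $A_{\tilde f}$ is the matrix of Lemma \ref{lem:weighted}.

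For $\tilde f=h_+$, the entries of $\tilde BTB$ are multiples of
$$\int_\Gamma\frac{dz}{h_-(z)(x_i-z)(x_k-z)},\qquad x_i,x_k\le-1.$$
These integrals vanish, as one sees by closing $\Gamma$ to the right. Thus $A_{h_+}=1$, which says that $U:=h_+(\mathbf x)^{-1/2}Oh_+(\mathbf y)^{1/2}$ is unitary. With $\phi=f/h_+$ we get
$$A_f=\phi(\mathbf x)^{-1/2}U\phi(\mathbf y)U^*\phi(\mathbf x)^{-1/2}.$$
Inverting this matrix replaces $\phi$ by $1/\phi$, that is, $f$ by $f^\sharp$. This is the first identity. The unitarity of $U$ also shows that the overlap is
$$\prod_{i\le0}\frac{h_+(x_i)}{h_+(y_i)}=\exp\Big(-\int_{-\infty}^0\xi(x)(\log h_+)'(x)\,dx\Big),$$
where $\xi$ is the phase of the finite system. This is \eqref{eq:S0}, and is the classical product formula in rank one \cite{OT}. The second identity now follows from \eqref{eq:weighted}, in which $\Pi=1$.

Now let the finitely supported measures converge weakly to $\nu_n$. Their phases are bounded, have a common compact support, vanish on $[-2\eps_0,2\eps_0]$, and converge weakly to $\xi_n$. So $h_+$ converges uniformly on $\Re z\le\eps_0$. Also $T$ converges uniformly on $\Gamma$. Hence the continuous kernels of $A_f-1$ and $A_{f^\sharp}-1$ converge uniformly on the support of $\nu^-$, and $J$ converges in trace norm. Since $\det A_f=\det(1+TJ)$, both identities in \eqref{eq:dual} pass to the limit.

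\emph{Step 3: conclusion.} By Lemma \ref{lem:moderate} and \eqref{eq:T0}, $\|A_f^{-1}\|=\|A_{f^\sharp}\|\lesssim1$. With $B,\tilde B$ formed from $f$, we have $J_n^0=B\tilde B$. Hence
$$(1+T_n^0J_n^0)^{-1}=1-T_n^0BA_f^{-1}\tilde B$$
is bounded uniformly in $n$.

The functions $T_n^0$ and the densities of the $\nu_n$ converge pointwise and boundedly. So the operators $1+T_n^0J_n^0$ and their adjoints converge strongly, to limits which depend only on $\delta$ and $t$. The limit and its adjoint are bounded below. Hence the limit is invertible, and the inverses converge strongly.

The asymptotics of \eqref{eq:S0} are computed in Appendix \ref{app:integral}.
\end{proof}

\section{Good sequences have convergent overlaps}\label{sec:converge}

We prove Proposition \ref{prop:converge}. Let $t$ be a Fermi point of $\CX$. A dilation by $K$ replaces $t$ by $t/K$, and multiplies $\bar S(N)$ by $K^\gamma$. We may therefore assume that $|t|\le\eps_0$.

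\subsection{Reduction to a fixed Hilbert space}

Let $\mathcal I=\{i\le0:x_i>t\}$. For large $n$ this finite set does not depend on $n$. Let $\iota$ be the inclusion of $\C^{\mathcal I}$ in $\ell^2(\{i\le0\})$. By \eqref{eq:weighted}, $A_f=1-\iota\iota^*+\tilde B_nT_nB_n$. The identity $\det(1+UU')=\det(1+U'U)$ then gives
$$\det A_f=\det(\CA_n^0+\Delta_n),$$
where the following operators act on $\C^{\mathcal I}\oplus\CH$:
$$\CA_n^0:=\begin{pmatrix}1&0\\0&1+T_n^0J_n^0\end{pmatrix},\qquad
\Delta_n:=\begin{pmatrix}-1&\iota^*\tilde B_n\\-T_nB_n\iota&T_nJ_n-T_n^0J_n^0\end{pmatrix}.$$
By \eqref{eq:weighted} and Proposition \ref{prop:model},
\begin{equation}\label{eq:ratio}
\frac{S_n}{S_n^0}=\Pi_n\,e^{-(\ell(Z_n)-\ell(Z_n^0))}\det\big(1+(\CA_n^0)^{-1}\Delta_n\big).
\end{equation}

\subsection{Passage to the limit}

Choose $x_*\in(-\frac12,-\frac14)$ which is not a level of $\CX$. Let $\Sigma$ be the union of the two rays $x_*+e^{\pm3\pi\ii/4}[0,\infty)$, oriented upwards. Outside a compact set, $\Gamma\cup\Sigma$ lies in $\Omega$. On compact parts of $\Gamma\cup\Sigma$, $Z_n\to Z$ and $Z_n^0\to Z^0$ uniformly. Also $Z$ is invertible on $\Gamma$. Using (G2), \eqref{eq:gap} and \eqref{eq:T0}, we obtain
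\begin{equation}\label{eq:decay}
\|Z_n-Z_n^0\|\lesssim\jb z^{-\alpha}\ \text{ on }\Gamma\cup\Sigma,\qquad
\|T_n\|\lesssim1,\quad\|T_n-T_n^0\|\lesssim\jb z^{-\alpha}\ \text{ on }\Gamma .
\end{equation}
We show that each factor in \eqref{eq:ratio} converges.

The finite product $\Pi_n$ converges to a positive number $\Pi$, by (G1).

By \eqref{eq:decay} and Cauchy's estimates in $\Omega$, the integrand of $\ell(Z_n)-\ell(Z_n^0)$ is $O(\jb z^{-1-\alpha}\log(2+|z|))$. So this difference converges to
$$\ell_\infty:=\frac1{2\pi\ii}\int_\Gamma\log f(z)\,\frac{d}{dz}\log\frac{\det Z(z)}{\det Z^0(z)}\,dz .$$

Finally, we claim that $\Delta_n$ converges in trace norm. Its off-diagonal blocks have bounded rank, and they converge by (G1) and \eqref{eq:decay}. Write the last block as
$$T_n(J_n-J_n^0)+(T_n-T_n^0)J_n^0 .$$
By Lemma \ref{lem:moderate}, $\zeta\mapsto\Psi_\zeta$ is holomorphic on the wedge bounded by $\Sigma$, with trace norm $O(\jb\zeta^{-1})$. For fixed $n$, $Z_n-Z_n^0=O(1/|\zeta|)$ at infinity. Cauchy's formula therefore gives
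\begin{equation}\label{eq:J1}
J_n-J_n^0=\sum_{x_*<x_i\le0}\Psi_{x_i}\,g_ig_i^*-\frac1{2\pi\ii}\int_\Sigma\Psi_\zeta\big(Z_n(\zeta)-Z_n^0(\zeta)\big)\,d\zeta,
\end{equation}
where the levels and marks are those of the $n$th system. The sum has boundedly many terms, and the integrand has trace norm $O(\jb\zeta^{-1-\alpha})$. Next,
\begin{equation}\label{eq:J2}
(T_n-T_n^0)J_n^0=\int_{-\infty}^{-1}(T_n-T_n^0)\Psi_x\,\nu_n(dx).
\end{equation}
Here the integrand has trace norm $\lesssim\|\jb z^{-\alpha}\psi_x\|\,\|\psi_x\|\lesssim\jb x^{-1-\alpha}$.

By dominated convergence, \eqref{eq:J1} and \eqref{eq:J2} converge in trace norm. Convergence in trace norm is preserved under left multiplication by a strongly convergent sequence. Hence $\Delta_n$ converges in trace norm to an operator $\Delta$, and $(\CA_n^0)^{-1}\Delta_n$ converges in trace norm to $(\CA^0)^{-1}\Delta$. Here $\Delta$ and $\CA^0$ are given by the same formulae as $\Delta_n$ and $\CA_n^0$, with $\CX$, $Z$, $Z^0$ and Lebesgue measure in place of their finite $n$ versions. We conclude that $S_n/\bar S(N)$ converges to
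\begin{equation}\label{eq:limit}
\CS_\delta(\CX)=c_\delta\,\Pi\,e^{-\ell_\infty}\det\big(1+(\CA^0)^{-1}\Delta\big).
\end{equation}
The right side involves only $\CX$ and $\delta$. Being the limit of $S_n/\bar S(N)$, it does not depend on the auxiliary choices.

\subsection{Analyticity}

Vary finitely many marks slightly. Then $Z(t)$ stays invertible with the same signature, so $t$ remains a Fermi point and \eqref{eq:limit} still applies. Now treat the varying $g_i$ and $g_i^*$ as independent complex variables. The change in $Z$ is a polynomial in these variables, and is bounded on $\Gamma\cup\Sigma$ by a small multiple of $\jb z^{-1}$. So \eqref{eq:decay} holds uniformly in a complex neighborhood. It follows that $\Delta$ and $\ell_\infty$ are holomorphic there, and hence so is \eqref{eq:limit}. This completes the proof of Proposition \ref{prop:converge}.

\section{Wigner matrices give good sequences}\label{sec:wigner}

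We prove Proposition \ref{prop:wigner}. Asymptotic normality of eigenvector coefficients is known from \cite{KY,TV2} under moment matching, and from \cite{BY,MY} in general. We need it jointly with the eigenvalues at a fixed energy, and we also need (G2). We obtain both from a direct comparison of frames.

\subsection{The frame does not matter}

\begin{lemma}[Change of frame]\label{lem:frame}
Let $\zeta_1,\dots,\zeta_k$ satisfy $|\zeta_l|\le3$ and $\Im\zeta_l\gtrsim1/n$. Let $\varphi(W,X)$ be a fixed smooth function, with derivatives of polynomial growth, of the matrices $X^*G(\zeta_l)X$ and the numbers $s(\zeta_l)$. Then, uniformly in deterministic frames $X_0$ and $X_1$,
$$\E\varphi(W,X_0)-\E\varphi(W,X_1)\prec n^{-1/2}.$$
\end{lemma}

\begin{proof}
Both frames lie in a subspace of dimension $2r+1$. Hence $X_1=e^LX_0$ for a skew-adjoint matrix $L$ over $\F$, of rank at most $2r+1$ and norm at most $\pi$. We bound the derivative of $\E\varphi(W,X)$ along the path $X=e^{\tau L}X_0$, $0\le\tau\le1$.

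For every orthogonal or unitary $U$ we have
\begin{equation}\label{eq:covariant}
\varphi(UWU^*,UX)=\varphi(W,X).
\end{equation}
Writing $\mathsf D$ for the derivative in $W$, we deduce that
$$\frac d{d\tau}\E\varphi=\E\,\mathsf D\varphi\big[[W,L]\big]=\sum_p\E\,w_pF_p,\qquad F_p:=\mathsf D\varphi\big[[Q_p,L]\big].$$
Put $d_i:=n^{-1/2}+\|Le_i\|+\|X^*e_i\|$. Then $\sum_id_i^2\lesssim1$, so $\sum_id_i\lesssim n^{1/2}$. If $Q_p$ belongs to the indices $i,j$, then $F_p/(d_i+d_j)$ is tame. Apply \eqref{eq:cumulant} to each term. The remainders add up to $\prec n^{-2}\sum_{i,j}(d_i+d_j)\lesssim n^{-1/2}$.

\emph{Second order terms.} If all the $w_p$ had variance $2/(\beta n)$, these terms would add up to
$$\frac2{\beta n}\,\E\sum_p\mathsf D^2\varphi\big[Q_p,[Q_p,L]\big].$$
This vanishes, since $\mathsf D^2\varphi$ is symmetric and $Q\mapsto[Q,L]$ is antisymmetric. The correction from the diagonal variances is $\prec n^{-1}\sum_id_i\lesssim n^{-1/2}$. The diagonal third order terms are smaller still.

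\emph{Off-diagonal third order terms.} Let $Q_p=\varpi e_ie_j^*+\bar\varpi e_je_i^*$. Then
$$-[Q_p,L]=\big(\varpi(Le_i)e_j^*+\bar\varpi e_j(Le_i)^*\big)+\big(\bar\varpi(Le_j)e_i^*+\varpi e_i(Le_j)^*\big).$$
The two brackets are treated in the same way, so we consider the first. Write $Le_i=\|Le_i\|v$ with $v$ a unit vector. The contribution of this bracket to $-\partial_p^2F_p$ is $\|Le_i\|\,\Xi(W,X,v)$, where
$$\Xi(W,X,v):=\mathsf D^3\varphi(W,X)\big[Q_p,\,Q_p,\,\varpi ve_j^*+\bar\varpi e_jv^*\big].$$
Let $U=I-2e_je_j^*$. Since $UQ_pU=-Q_p$ and $Ue_j=-e_j$, \eqref{eq:covariant} gives
$$\Xi(W,X,v)=-\Xi(UWU,UX,Uv).$$
The matrix $UWU$ is the Wigner matrix obtained by negating the off-diagonal entries in row and column $j$. Replacing $UX,Uv$ by $X,v$ changes the right side by $\prec d_j+|v_j|$. After that, Lemma \ref{lem:swap} with $k\le2n$ shows that replacing $UWU$ by $W$ changes its expectation by $\prec n^{-1/2}$. Hence
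$$\E\,\Xi(W,X,v)\prec d_j+|v_j| .$$
Since $\E w_p^3=O(n^{-3/2})$ and $\|Le_i\||v_j|=|L_{ji}|$, the third order terms add up to
$$\prec n^{-3/2}\sum_{i,j}\big(d_id_j+|L_{ji}|\big)\lesssim n^{-1/2}.\qedhere$$
\end{proof}

\subsection{A bound on all scales}

\begin{lemma}\label{lem:second}
Let $\zeta=E+z/N$, where $\frac12\le|z|\le20N$ and $\Im z\ge|z|/8$. Then
$$\E\|X^*G(\zeta)X-m(\zeta)\|^2+\E|s(\zeta)-m(\zeta)|^2\lesssim|z|^{-1/2}.$$
\end{lemma}

\begin{proof}
For $|z|\ge n^{1/10}$ this follows from Theorem \ref{thm:local}. Assume that $|z|\le n^{1/10}$, and put $\eta=\Im\zeta$, so that $n\eta\asymp|z|$.

We first treat $s$. Bounds of this kind are known \cite{CMS}; we give the short recursive moment argument (cf.\ \cite{LS}) which covers our hypotheses. Let
$$\mathcal D:=1+\zeta s+s^2=\frac1n\sum_pw_p\tr(Q_pG)+s^2 .$$
Apply \eqref{eq:cumulant} to $\E\,w_p\tr(Q_pG)\bar{\mathcal D}$. The third order terms, the remainders, and the correction from the diagonal variances contribute $\prec n^{-1/2}$ to $\E|\mathcal D|^2$. For the main terms we use
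$$\sum_p\tr(Q_pGQ_pG)=\tfrac\beta2(\tr G)^2+(1-\tfrac\beta2)\tr G^2,\qquad
\sum_p\tr(Q_pG)\tr(Q_pG^{*2})=\tr GG^{*2}.$$
The term containing $(\tr G)^2$ cancels $\E s^2\bar{\mathcal D}$. Since $|\tr G^2|\le n|s|/\eta$ and $|\tr GG^{*2}|\le n|s|/\eta^2$, we are left with
$$\E|\mathcal D|^2\lesssim\frac{\E|s||\mathcal D|}{n\eta}+\frac{\E(1+|s|^2)}{(n\eta)^2}+n^{-1/3}.$$
Now $|s|^2\lesssim1+|\mathcal D|$ and $n\eta\gtrsim1$. Young's inequality therefore gives $\E|\mathcal D|^2\lesssim|z|^{-2}$. Finally, $\mathcal D=(s-m)(s-1/m)$ and $\Im(s-1/m)\ge\Im m/|m|^2\gtrsim1$. Hence $\E|s-m|^2\lesssim|z|^{-2}$.

By Lemma \ref{lem:frame}, applied to the squared Frobenius norm of $X^*GX-m$, we may replace $X$ by a Haar distributed frame $\hat X$ independent of $W$. The cost is $O(n^{-1/3})$. Given $W$, the matrix $\hat X^*G\hat X$ has mean $sI$, and its entries have variance $O(n^{-2}\tr GG^*)=O(|s|/n\eta)$. Hence $\E\|\hat X^*G\hat X-m\|^2\lesssim|z|^{-1}$.
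\end{proof}

\subsection{Conclusion of the proof}

We first show that
$$C_n:=\sup_{z\in\Omega}|z|^{1/5}\|Z_n(z)-Z_N^{sc}(z)\|$$
is tight. Consider the part of $\Omega$ where $2^k\le|z|\le2^{k+1}$, with $2^k\le6N$. By Lemma \ref{lem:second} and the mean value property, the supremum of $\|Z_n-Z_N^{sc}\|^2$ over this part has expectation $O(2^{-k/2})$. Since $\sum_k2^{2k/5-k/2}<\infty$, this handles $|z|\le6N$.

If $|z|\ge6N$, then $\zeta=E+z/N$ satisfies $|\zeta|\ge4$. With overwhelming probability, $\|W\|\le3$ and $\|X^*GX-m\|\le n^{-1/5}$ on the circle $|\zeta|=4$. This follows from Theorem \ref{thm:local} on a fine net of points with $|\Im\zeta|\ge n^{-1/2}$, together with Lipschitz continuity. The maximum principle then gives $\|X^*GX-m\|\le4n^{-1/5}/|\zeta|\lesssim|z|^{-1/5}$ for $|\zeta|\ge4$. So $C_n$ is tight.

Next consider the pair of random measures
\begin{equation}\label{eq:measures}
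\Big(\sum_i\mathbf 1_{x_i},\ \sum_ig_ig_i^*\,\mathbf 1_{x_i}\Big),
\end{equation}
where $\mathbf 1_x$ is the unit mass at $x$. Suppose first that $X$ is replaced by an independent Haar frame. Then the $g_i^*/\sqrt n$ are the rows of a Haar frame independent of $W$. So any fixed number of marks converge to independent standard Gaussians, independent of the levels. By Theorem \ref{thm:sine}, \eqref{eq:measures} converges in distribution, in the vague topology, to the corresponding pair for $\CX_\beta$.

Now let $X$ be deterministic. The Stieltjes transforms of \eqref{eq:measures} are $\rho^{-1}s(E+z/N)$ and $\rho^{-1}X^*G(E+z/N)X$. These are Herglotz functions, and they are tight at $z=\ii$ by Lemma \ref{lem:second}. Hence they are tight for locally uniform convergence on the upper half-plane. By Lemma \ref{lem:frame}, their subsequential limits in law are the same as for a Haar frame. The representing measure of a Herglotz function depends continuously on the function. So \eqref{eq:measures} has the same limit as before.

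Finally, pass to a subsequence along which $C_n$ and \eqref{eq:measures} converge jointly in distribution. By Skorokhod's theorem we can couple the matrices so that the convergence is almost sure. Then (G2) holds. The limiting point process is simple and has no point at $0$, so each $x_i$ and each $g_ig_i^*$ converges. Choosing the phases of the eigenvectors, we obtain (G1). This proves Proposition \ref{prop:wigner}.

\section{The limit has no atoms}\label{sec:atoms}

We prove Proposition \ref{prop:atoms}.

\subsection{Emptying a window}

For a configuration $\CX$ and an integer $K\ge1$, let $\CX^K$ be obtained by setting $g_i=0$ whenever $-K\le x_i\le\kappa K$.

\begin{lemma}\label{lem:window}
For large $K$ the configuration $\CX^K$ is regular, and $K^{-\gamma}\CS_\delta(\CX^K)\to c_\delta$ as $K\to\infty$.
\end{lemma}

\begin{proof}
Dilate $\CX^K$ by $K$. This divides $\CS_\delta$ by $K^\gamma$, and the function $Z$ becomes
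$$Z^K(z)=Z(Kz)-\sum_{-K\le x_i\le\kappa K}\frac{g_ig_i^*}{x_i-Kz}.$$
By \eqref{eq:Zlimit}, $Z(Kz)\to\pi(\cot\delta+\ii)$ on the upper part of $\Omega$. Hence the representing measures $K^{-1}\sum_ig_ig_i^*\mathbf 1_{x_i/K}$ converge vaguely to $I\,dx$. It follows that $Z^K\to Z^0$ on $\Omega$. By \eqref{eq:carleson} the $Z^K$ are locally bounded on $D$, so the convergence is locally uniform on $D$.

By the choice of $\kappa$, $Z^0(0)$ is invertible and has $r_+$ positive eigenvalues. So $t=0$ is a Fermi point for large $K$. By \eqref{eq:carleson} and \eqref{eq:Zlimit}, $\|Z^K-Z^0\|\lesssim|z|^{-1/5}$ on $\Omega$, uniformly in $K$. Hence the bounds \eqref{eq:decay} hold for $Z^K$ and $Z^0$, uniformly for large $K$.

Now apply \eqref{eq:limit}. The set $\mathcal I$ is empty, $\Pi=1$, and the finite sum in \eqref{eq:J1} vanishes. By dominated convergence, $\ell_\infty\to0$ and $\Delta\to0$ in trace norm as $K\to\infty$.
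\end{proof}

\subsection{Refilling the window}

Fix a configuration with nonzero marks, and a window containing at least $r+1$ levels. Let $\CX(\mathbf g)$ be the configuration in which the marks in the window are replaced by the tuple $\mathbf g$.

\begin{lemma}\label{lem:ray}
For Lebesgue almost every $\mathbf g$, the configuration $\CX(\tau\mathbf g)$ is regular for all $\tau>0$.
\end{lemma}

\begin{proof}
The function $\CN$ of \eqref{eq:count} is integer valued, is defined and locally constant off a discrete set, and tends to $\pm\infty$ at $\pm\infty$. It therefore takes the value $0$ unless it jumps by at least $2$ at some point $y$.

If $y$ is not a level, the jump is at most $\dim\ker Z(y)$. If $y=x_i$, let $Z^{(i)}$ be $Z$ with the $i$th term removed. Taking a Schur complement, we see that for $t$ near $x_i$ the matrix
$$\begin{pmatrix}t-x_i&g_i^*\\g_i&Z^{(i)}(t)\end{pmatrix}$$
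has $1_{t>x_i}+n_+(Z(t))$ positive eigenvalues. So the jump is at most the dimension of its kernel at $t=x_i$. When $g_i\ne0$, this is the dimension of the kernel of the compression of $Z^{(i)}(x_i)$ to $g_i^\perp$.

The self-adjoint matrices with kernel of dimension at least $2$ form a finite union of submanifolds of codimension at least $3$. For nonzero real numbers $c_j$, the map $(g_j)\mapsto\sum_jc_jg_jg_j^*$ is a submersion wherever the $g_j$ span $\F^r$. Indeed, a self-adjoint matrix orthogonal to the range of the derivative annihilates every $g_j$.

Consider first the points $y$ which are not levels. Among the triples $(\mathbf g,\tau,y)$ with $\mathbf g$ spanning, those with $\dim\ker Z(y)\ge2$ have codimension at least $3$. Forgetting the two parameters $\tau$ and $y$, we obtain a null set of $\mathbf g$.

For $y=x_i$, fix $g_i\ne0$ and apply the same argument to the compression to $g_i^\perp$, varying the other marks in the window. There are at least $r$ of these, so they span almost everywhere. There are countably many $i$, and the lemma follows.
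\end{proof}

\subsection{Conclusion of the proof}

Fix $s_0\ge0$. Let $\mathcal E_K$ be the event that $[-K,\kappa K]$ contains at least $r+1$ levels, that $\CX_\beta^K$ is regular, and that $\CS_\delta(\CX_\beta^K)>s_0$. Since $\gamma>0$, Lemma \ref{lem:window} shows that $\P(\mathcal E_K)\to1$. The event $\mathcal E_K$ depends only on the levels and on the marks outside the window. Condition on these, and assume that $\mathcal E_K$ holds. The tuple $\mathbf g$ of marks in the window is still standard Gaussian.

By Lemma \ref{lem:ray} and Proposition \ref{prop:converge}, for almost every $\mathbf g$ the function $\tau\mapsto\CS_\delta(\CX(\tau\mathbf g))$ is defined and real analytic on $[0,\infty)$. It exceeds $s_0$ at $\tau=0$, so it equals $s_0$ for at most countably many $\tau$. Integrating in polar coordinates, we find that almost surely $\CX(\mathbf g)$ is regular and $\CS_\delta(\CX(\mathbf g))\ne s_0$. Letting $K\to\infty$ shows that $\CX_\beta$ is almost surely regular and that there is no atom at $s_0$.

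By continuity, $\CS_\delta(\CX(\mathbf g))>s_0$ for all small $\mathbf g$. Hence $\P(\CS_\delta(\CX_\beta)>s_0)>0$.

It remains to produce small values. Choose $\kappa'>0$ so that $\pi\cot\delta-\log\kappa'$ is invertible and has $r'\ne r_+$ positive eigenvalues. Set the marks in $[-K,\kappa'K]$ to zero. By the first paragraph of the proof of Lemma \ref{lem:window}, for large $K$ the new function $Z(t)$ is invertible on $[x_{-r},x_{r+1}]$, with $r'$ positive eigenvalues. So there is a Fermi point $t$ with $k(t)=r_+-r'\ne0$.

In the approximating systems, with the same marks set to zero, $u_0$ and $u_1$ are eigenvectors of both $H$ and $H'$. If $t>x_1$, then $P'u_1=u_1$ and $Pu_1=0$. If $t<x_0$, then $Pu_0=u_0$ and $P'u_0=0$. In either case the overlap vanishes, so $\CS_\delta=0$ at this regular configuration. Conditioning and continuity, as above, give $\P(\CS_\delta(\CX_\beta)<\eps)>0$. This proves Proposition \ref{prop:atoms}.

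\appendix

\section{The overlap of the comparison model}\label{app:integral}

We finish the proof of Proposition \ref{prop:model} by evaluating \eqref{eq:S0} in one channel. Put
$$I(\phi,\phi'):=\int_{-\infty}^0\int_0^\infty\frac{\phi(x)\phi'(y)}{(y-x)^2}\,dy\,dx,\qquad\chi_n(x):=\xi_\theta(E+x/N)\,1_{|x|>1}.$$
The form $I$ is invariant under dilations. So \eqref{eq:const} with $\eps=1/N$ gives
$$e^{-I(\chi_n,\chi_n)}=(1+o(1))\,C(E,\theta)N^{-q^2}.$$
Let $\phi_n=\xi_n-\chi_n$. It suffices to show that
$$I(\xi_n,\xi_n)-I(\chi_n,\chi_n)=I(\phi_n,\xi_n)+I(\chi_n,\phi_n)$$
converges to a finite limit which depends only on $\delta$. We treat the first term; the second is handled in the same way.

On the region $|x|\le c_0N$, \eqref{eq:xi} bounds the integrand by a multiple of
$$\jb x^{-1}(y-x)^{-2}\,1_{|x|,|y|\ge2\eps_0},$$
which is integrable. Almost everywhere, $\chi_n(x)\to q1_{|x|>1}$ and $\xi_n(x)\to\pi^{-1}\arg\big(qZ^0(x+\ii0)\big)$. Both limits depend only on $\delta$. So this region contributes a limit of the required kind, by dominated convergence.

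The region $|x|>c_0N$ contributes at most $\int_{|\lambda|>c_0}|\phi_n(N\lambda)|\,d\lambda/|\lambda|$. The functions $\phi_n(N\lambda)$ are bounded and have a common compact support. By \eqref{eq:hboundary} they tend to zero almost everywhere. Hence this contribution is $o(1)$.

Taking the product over the $r$ channels gives $S_n^0=(c_\delta+o(1))\bar S(N)$.

\end{document}
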